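\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{rem}{Remark}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bG}{\overline{G}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\title{Optimal lifting and the Sarnak--Xue counting conjecture for all Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simply connected Chevalley group. We prove the Sarnak--Xue bound for the number of elements of the principal congruence subgroup of level $q$ in a ball, for every $q$. It follows that almost every element of $G(\Z/q\Z)$ has a lift to $G(\Z)$ of essentially the smallest possible size. Both statements were known for $SL_n$, through the Kuznetsov formula. We count one conjugacy class at a time, using a bound for orbital integrals that is uniform in the class, the place and the level.
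\end{abstract}

\vspace{5mm}

Let $G$ be a simply connected, almost simple Chevalley group over $\Z$, with Lie algebra $\mathfrak g$ and adjoint group $\bG$. Fix a split maximal torus $T$ and a Borel subgroup containing it. We write $W$ for the Weyl group, $h$ for the Coxeter number, $\omega_1,\dots,\omega_r$ for the fundamental weights (numbered as in Bourbaki), $\rho$ for their sum and $\nu$ for the number of positive roots. Thus $d=\dim G=2\nu+r=r(h+1)$. Put $\Gamma=G(\Z)$ and let $\Gamma(q)$ be the kernel of the surjection $\Gamma\to G(\Z/q\Z)$. Its index is $\asymp q^d$. For $g\in G(\C)$, let $a(g)$ be its Cartan projection and set
$$\|g\|=e^{\rho(a(g))}.$$
This is the operator norm of $g$ in the irreducible representation $V_\rho$ of highest weight $\rho$. The set $\{\|g\|\leqslant X\}$ in $G(\R)$ has volume $X^{2+o(1)}$. Implied constants, and the constants denoted by $C$, are independent of the level, the radius, the conjugacy class and the prime under consideration. The value of $\eps>0$ may change from line to line.

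Let $\tau$ be a non-trivial real algebraic representation of $G$. Choose a norm on its endomorphisms, and let $B_R$ be the set of $g\in G(\R)$ such that $\tau(g)$ has norm at most $R$. The set $\Gamma\cap B_R$ can cover most of $G(\Z/q\Z)$ only if it has $\gg q^d$ elements. Our main result is that slightly more than this suffices.

\begin{theo}\label{lifting}
For every $\eps>0$ there is $\delta>0$ with the following property. If $|\Gamma\cap B_R|\geqslant q^{d+\eps}$, then the proportion of elements of $G(\Z/q\Z)$ having no lift in $\Gamma\cap B_R$ is $O(q^{-\delta})$.
\end{theo}

For example, almost every element of $Sp_{2g}(\Z/q\Z)$ lifts to a matrix of $Sp_{2g}(\Z)$ with entries at most $q^{(2g+1)/(g+1)+\eps}$, and this exponent is optimal.

\begin{rem}
For $SL_2$, Theorem \ref{lifting} is due to Sarnak \cite{S}. It rests on a counting estimate that Sarnak and Xue \cite{SX} conjectured in general. Golubev and Kamber \cite{GK} formulated both problems for semisimple groups of any rank and showed that counting implies lifting. For $SL_n$, the two statements were proved by Assing--Blomer \cite{AB} and Jana--Kamber \cite{JK} for squarefree $q$, and by Assing--Blomer--Nelson \cite{ABN} for all $q$. Their proofs use Whittaker expansions and the known structure of the spectrum of $GL_n$. To our knowledge the problem was open for general $G$, in particular for the symplectic and spin groups of arbitrary rank and for the exceptional groups.
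\end{rem}

The counting estimate takes the following form.

\begin{theo}\label{counting}
For all $q\geqslant1$ and $X\geqslant q^d$, we have
$$\sum_{\gamma\in\Gamma(q),\ \|\gamma\|\leqslant X}\|\gamma\|^{-1}\ll X^{1+\eps}q^{-d}.$$
Consequently, for all $X\geqslant 1$,
$$|\{\gamma\in\Gamma(q):\|\gamma\|\leqslant X\}|\ll (qX)^\eps\left(X^2q^{-d}+X\right).$$
\end{theo}

\begin{rem}
The constants are ineffective, because we use the Brauer--Siegel theorem. We make no claim about multiplicities in the discrete spectrum, which would require control in the cusps. Conjugacy classes were used for the density problem on products of copies of $SL_2$ in \cite{FHMM}, and the idea of indexing them by integral points of $T/W$ is emphasized in \cite{FLN}.
\end{rem}

Proof that {\it Theorem \ref{counting}} implies {\it Theorem \ref{lifting}}: We follow the scheme of \cite{S,GK}. We may assume that $B_R$ is bi-invariant under a maximal compact subgroup. By \cite{GW,M}, both $\vol B_R$ and $|\Gamma\cap B_R|$ are $\asymp R^\alpha(\log R)^{\alpha'}$, with $\alpha>0$. Choose $R_0$ so that $E=\Gamma\cap B_{R_0}$ has $\asymp q^d$ elements. A unit neighborhood of the double coset of $g$ has volume $\gg\|g\|^2$. Hence $\|\gamma\|\ll q^d$ on $E^{-1}E$. Spherical coefficients of the regular representation are dominated by Harish-Chandra's function $\Xi$ (see \cite{CHH}), so
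$$|E\cap E\gamma|\ll\vol(B_{CR_0}\cap B_{CR_0}\gamma)\ll q^d\,\Xi(\gamma)\ll q^d\|\gamma\|^{-1+o(1)}.$$
Let $m$ be the image in $G(\Z/q\Z)$ of the uniform probability on $E$. Summing over $\gamma\in\Gamma(q)$, Theorem \ref{counting} gives $\|m\|_2^2\leqslant q^{-d+o(1)}$.

A fixed lazy symmetric random walk generating $\Gamma$ has a spectral gap on $G(\Z/q\Z)$ independent of $q$, by property (T) or, for $SL_2$, by Selberg's theorem. Convolve $m$ with $\lfloor\eta\log q\rfloor$ steps of this walk. The result is at squared $\ell^2$-distance at most $q^{-d-c\eta+o(1)}$ from the uniform probability, with $c>0$. Its support therefore misses a proportion at most $q^{-c\eta+o(1)}$ of the group. This support lifts to $B_{R_0q^{C\eta}}$, which lies in $B_R$ when $\eta$ is small in terms of $\eps$ and $q$ is large. $\blacksquare$

\vspace{2mm}

For $q\leqslant 2$, Theorem \ref{counting} is the trivial volume bound. From now on $q\geqslant3$. We first describe the geometric conjugacy classes that meet $\Gamma(q)$.

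Let $\gamma\in\Gamma(q)$ and let $z\in T(\overline\Q)$ be conjugate to its semisimple part. Then

(1) \quad every character of $T$ takes at $z$ a value in $1+q\overline\Z$, and $f(z)\in\Z$ for all $f\in\Z[T]^W$.

No non-trivial root of unity lies in $1+q\overline\Z$. So the characters trivial on $z$ form a saturated lattice, and the centralizer of $z$ is a Levi subgroup $H$, which we may take to be standard. Moreover $z$ lies in the identity component $Z_H$ of the center of $H$, and in the open subset $Z_H^{reg}$ where no root outside $H$ equals $1$. The class $\cO$ of $\gamma$ is thus the class of $zu$, where $u$ belongs to a fixed finite set of unipotent elements of $H(\Q)$. Its dimension is $2k$, with
$$k=\nu-\nu_H+k_u .$$
Here $\nu_H$ is the number of positive roots of $H$ and $2k_u$ is the dimension of the $H$-class of $u$.

The centralizer $J_0$ of $zu$ in $\bG$ depends only on $(H,u)$. Its component group $A(u)$ is that of the centralizer of $u$ in the adjoint group of $H$. Only the simple factor of $H$ not of type $A$, if there is one, contributes to it. By the classification of unipotent classes \cite[Chapters 6 and 8]{CM}:

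(2) \quad If $H\neq G$, then either $A(u)$ is an elementary abelian $2$-group, or $A(u)\simeq S_3$, $k_u\geqslant29$ and $(G,H)$ has type $(E_7,E_6)$, $(E_8,E_7)$, $(E_8,E_6A_1)$ or $(E_8,E_6)$.

Finally, put $D(z)=\prod_\beta(1-\beta(z))$, where $\beta$ runs over the distinct restrictions to $Z_H$ of the roots outside $H$. Galois conjugates of $z$ are $W$-conjugates with the same centralizer, so $D(z)$ is a nonzero rational integer. Theorem \ref{counting} will follow from two lemmas. The first bounds the contribution of a class, and the second counts the classes.

\begin{lem}\label{oneclass}
For $X\geqslant q$, the sum of $\|\gamma\|^{-1}$ over the $\gamma\in\cO\cap\Gamma(q)$ with $\|\gamma\|\leqslant X$ is
$$\ll\begin{cases}X^\eps&\text{if }H=G,\\ X^\eps q^{-k}&\text{if $H\neq G$ and $A(u)$ is abelian},\\ X^\eps q^{-k}|D(z)|&\text{otherwise.}\end{cases}$$
\end{lem}

\begin{lem}\label{classes}
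Let $X=q^{\lambda d}$ with $\lambda\geqslant1$. The number of $z\in Z_H^{reg}(\overline\Q)$ satisfying (1) and $\|z\|\leqslant X$ is
$$\ll X^\eps q^{(\lambda-1)d+\nu-\nu_H}.$$
It is $\ll X^\eps q^{\lambda(h+1)-2}$ if $\dim Z_H=1$, and $\ll X^\eps q^{73\lambda-20}$ if $(G,H)$ has type $(E_8,E_6)$.
\end{lem}

Proof that {\it Lemmas \ref{oneclass} and \ref{classes}} imply {\it Theorem \ref{counting}}: We have $\|z\|\leqslant\|\gamma\|$ and $k\geqslant\nu-\nu_H$. So the classes in the first two cases of Lemma \ref{oneclass} contribute $\ll X^\eps q^{(\lambda-1)d}=X^{1+\eps}q^{-d}$.

In the remaining cases we must bound $D(z)$. Let $m_\beta$ be the multiplicity of the restricted root $\beta$. Then
$$|D(z)|\ll\prod_{|\beta(z)|>1}|\beta(z)|,\qquad \prod_{|\beta(z)|>1}|\beta(z)|^{m_\beta}=\|z\|^2\leqslant q^{2\lambda d}.$$
For the first three pairs in (2), the positive restricted roots $\beta,2\beta,\dots$ have multiplicities $(27)$, $(56,1)$ and $(54,27,2)$. This gives $|D(z)|\ll q^{27\lambda}$. Since $k\geqslant h+28$, the total exponent of $q$ is at most $(h+28)(\lambda-1)$.

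For the last pair, the restricted roots form a system of type $G_2$, with multiplicity $27$ on short roots and $1$ on long roots. The sum of the positive long roots is at most twice that of the positive short roots. Hence $|D(z)|\ll q^{52\lambda}$, as $496\cdot3/29<52$. Since $k\geqslant84+29$, the exponent is at most $125\lambda-133$. In every case it is at most $(\lambda-1)d$.

The second assertion of the theorem follows by applying the first with radius $\max(X,q^d)$. $\blacksquare$

\vspace{2mm}

We shall deduce Lemma \ref{oneclass} from local volume bounds. Let $\kappa$ be the Killing form. For $\gamma\in\cO$, put $A=\Ad\gamma^{-1}$. Left translation identifies the tangent space of $\cO$ at $\gamma$ with $(A-1)\mathfrak g$. The formula
$$\mathcal B\big((A-1)Y,(A-1)Y'\big)=\kappa\big((A-1)Y,Y'\big)$$
defines an invariant non-degenerate bilinear form on this space, rational over $\Q$. We give $\cO(\Q_v)$ the measure $\mu_v=|\det\mathcal B|_v^{1/2}$. Let $K_p(q)$ be the kernel of $G(\Z_p)\to G(\Z_p/q\Z_p)$. We call $\gamma\in\cO(\Q_p)\cap G(\Z_p)$ {\it degenerate at $p$} if the reduction of $A-1$ modulo $p$ has rank less than $2k$.

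\begin{lem}\label{local}
There is an integer $M\geqslant1$, depending only on $G$, such that the following hold.

(a) For every prime $p$, we have $\mu_p(\cO(\Q_p)\cap K_p(q))\ll|q|_p^k$.

(b) The integral of $\|\gamma\|^{-1}d\mu_\infty$ over $\{\gamma\in\cO(\R):\|\gamma\|\leqslant X\}$ is $\ll X^\eps$.

(c) Let $p\nmid MD(z)$. The degenerate elements have measure $O(1/p)$. The non-degenerate elements are the $\Z_p$-points of a smooth $\bG$-scheme which, over $\Z_p^{nr}$, becomes the orbit $\bG/J_0$ of $zu$. On this scheme $\det\mathcal B$ is a unit.
\end{lem}

We also need the formula for Tamagawa numbers (\cite[Th\'eor\`eme 10.1]{Sa}, together with Weil's conjecture, proved by Langlands, Lai, Kottwitz and Chernousov).

\begin{theo}\label{tamagawa}
Let $L$ be a connected unimodular linear group over $\Q$, with gauge form $\omega$. Let $\Lambda(s)$ be the Artin $L$-function of its geometric character group, and $\Lambda^*$ its leading coefficient at $s=1$. Give $L(\A)$ the measure $(\Lambda^*)^{-1}|\omega|_\infty\prod_p\Lambda_p(1)|\omega|_p$. If $(\psi_i)$ is a basis of the group of rational characters, then the subset of $L(\A)/L(\Q)$ on which all $\log|\psi_i|$ lie in $[0,1]$ has volume $|\operatorname{Pic}L|/|\ker^1(\Q,L)|$.
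\end{theo}

Proof that {\it Lemma \ref{local}} implies {\it Lemma \ref{oneclass}}: Assume first that $H\neq G$. We unfold an adelic average, in the manner of Borovoi and Rudnick \cite{BR}. Let $\mathcal S$ be the set over which we sum. Considering a nonzero minor of $A-1$ gives:

(3) \quad For $\gamma\in\mathcal S$, the product of the primes at which $\gamma$ is degenerate is at most $X^C$.

Write $J_\gamma$ for the centralizer of $\gamma$ in $\bG$, and fix $\gamma_0\in\mathcal S$. The fiber of $\bG/J_{\gamma_0}^\circ\to\cO$ over $\gamma$ defines a class $\xi\in H^1(\Q,\pi_0(J_{\gamma_0}))$. This partitions $\mathcal S$ into subsets $\mathcal S_\xi$. For a non-empty $\mathcal S_\xi$, let $m_\xi\leqslant X^C$ be the product of the primes $p\nmid MD(z)$ at which all its elements are degenerate. We claim that
$$(4)\qquad \sum_{\gamma\in\mathcal S_\xi}\|\gamma\|^{-1}\ll X^\eps q^{-k}m_\xi^{-1}.$$

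Choose $\gamma_1\in\mathcal S_\xi$ and put $\cX=\bG/J_{\gamma_1}^\circ$. Every element of $\mathcal S_\xi$ lifts to $\cX(\Q)$. On $\cX$, the form $\det\mathcal B$ is a rational multiple of the square of an invariant gauge form. By the product formula, we may use the pull-backs of the $\mu_v$ to define its Tamagawa measure.

Define $F=\prod F_v$ on $\cX(\A)$ by pulling back the following functions from $\cO$. At infinity, $F_\infty(\gamma)$ is $\|\gamma\|^{-1}$ for $\|\gamma\|\leqslant CX$, and $0$ otherwise. For $p\mid MD(z)$, which includes all $p\mid q$, let $F_p$ be the indicator function of $K_p(q)$. For the other primes, $F_p$ is supported on $G(\Z_p)$ and equals $p^{-\eps}$ on degenerate elements. On non-degenerate elements it equals $0$ if $p\mid m_\xi$, and $1$ otherwise.

Let $\Omega\subset\bG(\A)$ be the product of a compact neighborhood of $1$ in $\bG(\R)$ with $\bG(\widehat\Z)$. By (3), the left side of (4) is
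$$\ll X^{C\eps}\int_\Omega\sum_{x\in\cX(\Q)}F(gx)\,dg\ll X^{C\eps}\sum_{x\in\bG(\Q)\backslash\cX(\Q)}\int_{\bG(\A)/L_x(\A)}F(gx)w_x(g)\,dg.$$
Here $L_x$ is the stabilizer of $x$, and $w_x(g)$ is the volume of the set of $l\in L_x(\A)/L_x(\Q)$ with $gl\in\Omega\,\bG(\Q)$. We show that, when $F(gx)\neq0$,
$$(5)\qquad w_x(g)\ll(\log X)^r\,|\ker^1(\Q,L_x)|^{-1}.$$
If $w_x(g)\neq0$, we may change the representatives $x$ and $g$ so that $g\in\Omega$. Then $x$ lies over some $\gamma\in\Gamma(q)$ with $\|\gamma\|\ll X$. The image of the morphism $(y,z)\mapsto(yzuy^{-1},z)$ has a finite stratification over which this morphism has finite multisections. Therefore $\gamma=yzuy^{-1}$ for an algebraic point $y$ of bounded degree and height at most $X^C$. Thus $L_x=yJ_0^\circ y^{-1}$.

Fix characters $\psi_j$ generating the character group of $J_0^\circ$ as a monoid. The variety $\bG/J_0^\circ$ is quasi-affine, being finite over a conjugacy class. So $J_0^\circ$ is observable, and each $\psi_j$ is the character of an eigenvector $v_j$ in some representation of $\bG$. Suppose that $gl\in\Omega\,\bG(\Q)$. Then the adelic height of $lyv_j$ is $\gg1$, whereas that of $yv_j$ is at most $X^C$. So $|\psi_j(y^{-1}ly)|\geqslant X^{-C}$ for all $j$, which also gives upper bounds of the form $X^C$. There are only finitely many possibilities for the image of the Galois group in the automorphism group of the character lattice. Hence a basis of the rational characters satisfies $\log|\psi(l)|=O(\log X)$, and $|\operatorname{Pic}L_x|\ll1$. Theorem \ref{tamagawa} now gives (5).

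Each $\bG(\A)$-orbit contains at most $|\ker^1(\Q,L_x)|$ orbits of $\bG(\Q)$ in $\cX(\Q)$. The groups $L_x$ are inner forms of each other, so they have the same $\Lambda$. The left side of (4) is therefore
$$\ll X^{C\eps}\Lambda^*\int_{\cX(\R)}F_\infty\ \prod_p\Big(\Lambda_p(1)^{-1}\int_{\cX(\Q_p)}F_p\Big).$$
Call $p$ bad if it divides $MD(z)$ or if $\gamma_1$ is degenerate at $p$. The product of the bad primes is at most $X^C$. By Lemma \ref{local}, the factor at a bad prime is $\ll|q|_p^k$, and is $\ll1/p$ if $p\mid m_\xi$. Together these factors contribute $\ll X^\eps q^{-k}m_\xi^{-1}$.

At any other prime, Lemma \ref{local}(c) and Lang's theorem show that the non-degenerate part of $\cX(\Q_p)$ has measure
$$p^{-2k}|\bG(\mathbb F_p)|/|J_{\gamma_1}^\circ(\mathbb F_p)|=\Lambda_p(1)\big(1+O(p^{-2})\big).$$
The corresponding factor is thus $1+O(p^{-1-\eps})$. Finally, $\Lambda$ is attached to a rational representation which splits over a field of bounded degree, unramified outside the bad primes. Artin's induction theorem and the Brauer--Siegel theorem give $\Lambda^*\ll X^\eps$. With Lemma \ref{local}(b), this proves (4).

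We now sum over $\xi$. Suppose that $A(u)$ is abelian. The Galois action on $\pi_0(J_{\gamma_0})$ is then trivial. Indeed, this group has order at most $2$ for a factor of type $D_4$, $E_6$ or $E_7$. For the other classical factors, it is a subquotient of a product of groups of order $2$ indexed by the sizes of Jordan blocks. By Lemma \ref{local}(c), $\xi$ is unramified at every $p\nmid MD(z)m_\xi$ where $\gamma_0$ is non-degenerate. So each value of $m_\xi$ arises from $\ll X^\eps$ classes, and $\sum_\xi m_\xi^{-1}\ll X^\eps$.

Suppose that $A(u)\simeq S_3$. As $S_3\simeq\operatorname{Aut}S_3$, the class $\xi$ is determined by the Galois action on $\pi_0(J_\gamma)$, for $\gamma\in\mathcal S_\xi$. This action corresponds to a cubic \'etale algebra, unramified outside $MD(z)m_\xi$. By class field theory, the number of such algebras unramified outside $n$ is $\ll n^\eps\sum_{\Delta\mid 4n}h_3(\Delta)$. Here $\Delta$ is $1$ or a fundamental discriminant, and $h_3$ is the order of the $3$-torsion of the class group. By \cite{DH}, $\sum_{|\Delta|\leqslant Y}h_3(\Delta)\ll Y$. So the sum of these numbers over $n\leqslant Y$ is $\ll Y^{1+\eps}$. A dyadic decomposition gives $\sum_\xi m_\xi^{-1}\ll X^\eps|D(z)|$, as required.

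There remains the case $H=G$, where $\gamma$ is unipotent and we can ignore the congruence. Fix one of the finitely many unipotent $G(\R)$-classes $\mathcal C$, and a compact subset $\mathcal C_0$ of positive measure. Let $\gamma\in\mathcal C\cap\Gamma$, with centralizer $Z$ in $G(\R)$. For $E\subset G(\R)$, put
$$w_E(y\gamma y^{-1})=\vol\{\zeta\in Z/(Z\cap\Gamma):y\zeta\in E\Gamma\}.$$
For any $f\geqslant0$, the integral over $x\in E\Gamma/\Gamma$ of $\sum f(x\gamma'x^{-1})$, where $\gamma'$ runs over the $\Gamma$-class of $\gamma$, is $\int_{\mathcal C}fw_E\,d\mu_\infty$. Thus this $\Gamma$-class contributes $\ll\int F_\infty w_\Omega\,d\mu_\infty$, where $\Omega$ is now a compact neighborhood of $1$ in $G(\R)$.

At a point where $F_\infty w_\Omega\neq0$, some minor of $A-1$ of order $2k$ is $\gg1$, by integrality. By the \L ojasiewicz inequality, such a point can be conjugated to any point of $\mathcal C_0$ by an element of norm at most $X^C$. The value of $w_\Omega$ there is then at most $\inf_{\mathcal C_0}w_E$, with $E=\{\|g\|\leqslant X^{C'}\}$. Using Lemma \ref{local}(b) and summing over $\Gamma$-classes, we obtain the bound
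$$X^\eps\int_{E\Gamma/\Gamma}n(x)\,dx,\qquad n(x)=|\{\gamma\in\Gamma:x\gamma x^{-1}\in\mathcal C_0\}|.$$
On a Siegel set with torus variable $a$, the measure has density $e^{-2\rho(a)}$. A ball of bounded radius around $x$ projects onto a set of measure $\gg e^{-2\rho(a)}$, and a larger ball of bounded radius covers this set $n(x)$ times. Hence $n(x)\ll e^{2\rho(a)}$. On $E\Gamma/\Gamma$ we have $a=O(\log X)$, so the integral is $\ll(\log X)^r$. $\blacksquare$

\vspace{2mm}

Proof of {\it Lemma \ref{local}}: As in \cite{R}, we use a Jacobson--Morozov grading $\mathfrak h=\bigoplus\mathfrak h_i$ of the Lie algebra of $H$ attached to $u$. We choose $u$ so that this grading is dominant. Let $P$ and $V$ be the subgroups of $H$ with Lie algebras $\mathfrak h_{\geqslant0}$ and $\mathfrak h_{\geqslant2}$. The centralizer of $u$ in $H$ lies in $P$, the $P$-class of $u$ is open in $V$, and the other elements of $V$ have smaller $H$-classes.

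Let $HN$ be the standard parabolic subgroup with Levi factor $H$, and put $Q=PN$ and $U=VN$. Since $z\in Z_H^{reg}$, conjugation is an isomorphism $N\times zV\to zU$. Therefore
$$Y_z:=G\times^QzU=G\times^PzV.$$
This variety is smooth and proper over $G$, and it contains $\cO$ as the open subset where $A-1$ has rank $2k$.

Let $N_Q^-$ be the unipotent radical opposite to that of $Q$. We cover $Y_z$ by the charts
$$\gamma=gbg^{-1},\qquad g=\dot wn^-\in\dot wN_Q^-,\qquad b=zy,\qquad y=vn\in VN,$$
with $w\in W$. Conjugate tangent vectors back by $g$, and write $A=\Ad b^{-1}$. A tangent vector is then $(A-1)\theta+\eta$, where $\theta=g^{-1}dg$ and $\eta=b^{-1}db\in\mathfrak u$. On $\cO$ we have $\eta=(A-1)Z$ with $Z\in\mathfrak q$. As $\mathfrak u$ is orthogonal to $\mathfrak q$, we get
$$(6)\qquad \mathcal B=\kappa((A-1)\theta,\theta')+\kappa(\eta,\theta')-\kappa(\theta,A^{-1}\eta').$$
This matrix is block anti-triangular, with middle block $\mathfrak u^\perp/\mathfrak q=\mathfrak h_{-1}$. Also $\det(\Ad b|\mathfrak u)=\rho(z)^2$. Hence
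$$(7)\qquad \det\mathcal B=\rho(z)^2\Delta(v)\,(dn^-\,dv\,dn)^2,$$
where $\Delta$ is a fixed polynomial on $V$. Up to a constant, it is the polynomial obtained from the same computation for the class of $u$ in $H$.

We prove (a). Let $E=\Q_p(z)$, a Galois extension of degree at most $|W|$, with ring of integers $\mathfrak o$. Since $G/Q$ is projective, every $\gamma\in\cO(\Q_p)\cap K_p(q)$ lies in a chart in which $n^-$ is integral. Then $z\equiv y\equiv1\bmod q$. Let $x_1,\dots,x_{2k}\in\mathfrak o$ be the root coordinates of $n^-$, together with those of $y$ divided by $q$. In these coordinates every term of (6) is divisible by $q$. On this part of $\cO(\Q_p)$ we thus have
$$\mu_p\leqslant|q|_p^k\,|dx_1\wedge\dots\wedge dx_{2k}|.$$
Expand the $x_i$ in a $\Z_p$-basis of $\mathfrak o$, with components $x_{il}\in\Z_p$. The last density is at most the maximum of the $|dx_{1l_1}\wedge\dots\wedge dx_{2k,l_{2k}}|$. Each $x_{il}$ is a linear combination of Galois conjugates of $x_i$. So the maps $(x_{1l_1},\dots,x_{2k,l_{2k}})$ belong to a family of rational maps of finite type, independent of $p$ and $z$. Their fibers therefore have boundedly many isolated points. They take values in $\Z_p^{2k}$, so each of these densities has bounded integral, by the change of variables formula. This proves (a).

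We prove (b). Here we cover $\cO(\R)$ by complex charts in which $n^-$ is bounded. Let $\pi$ be the projection of $V_\rho$ onto the sum of the weight spaces on which $Z_H$ acts by $\rho$. Let $R(y)$ be the operator norm of $\pi y$. Then
$$(8)\qquad \|\gamma\|\gg|\rho(z)|R(y),\qquad 1\leqslant R(y)\ll X^2.$$
We first show that, for Lebesgue measure,
$$(9)\qquad \int_{U(\C)}|\Delta(v)|\,R(vn)^{-2-2\eps}\,dv\,dn<\infty.$$
Let $v=k_1e^{a_H(v)}k_2$ be a Cartan decomposition in $H$, and let $v_\rho$ be a unit highest weight vector. Taking adjoints gives
$$R(vn)\geqslant e^{\rho(a_H(v))}\|(k_2nk_2^{-1})^*v_\rho\|.$$
The integral in $n$ then converges, by the Gindikin--Karpelevich formula. What remains is the integral of $e^{-(2+2\eps)\rho(a_H(\cdot))}$ over the class of $u$ in $H(\C)$.

This is finite because complex unipotent orbital integrals are tempered. More precisely, by \cite{BV,HK}, a nilpotent orbital integral on $\mathfrak h(\C)$ is the value at $0$ of a constant coefficient differential operator applied to the normalized regular orbital integral. Transport this identity by the exponential map, and write regular orbital integrals as integrals over a maximal compact subgroup and a maximal unipotent subgroup $N_H$. Applying it to smoothed indicator functions of unit Cartan shells bounds our integral by a constant times $\int_{N_H(\C)}e^{-(2+2\eps)\rho(a_H(n))}dn$. This converges, again by Gindikin--Karpelevich, and (9) follows.

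Now take a smooth projective birational model of $U$ on which $\Delta$, the form $dv\,dn$ and the fractional ideal generated by the entries of $\pi y$ are simultaneously monomial. It is covered by finitely many compact charts with algebraic coordinates $t_i$, $|t_i|\leqslant1$, in which
$$|\Delta|^{1/2}R^{-1-\eps}|dv\,dn|\asymp\prod|t_i|^{c_i-1}\,|\textstyle\bigwedge dt_i|.$$
By (9), all $c_i$ are positive. None of this depends on $z$. Consider the part of $\cO(\R)$ where $|t_i|\asymp2^{-j_i}$. Taking real and imaginary parts and arguing as in (a), we see that the integral of $|dn^-\wedge\bigwedge dt_i|$ over it is $\ll\prod2^{-j_i}$. By (7) and (8), the integral in (b) is $\ll X^{2\eps}\sum_{j_i\geqslant0}\prod2^{-j_ic_i}\ll X^{2\eps}$.

We prove (c). Choose $M$ so that, for all $(H,u)$, the family $Y_z$ over $Z_H^{reg}$ extends over $\Z[1/M]$ with the properties above. We also require that $J_0$ be smooth over $\Z[1/M]$, with a Levi decomposition and finite \'etale component group, and that $\Delta$ be a unit on the open orbit.

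Let $p\nmid MD(z)$. The reduction of $z$ lies in $Z_H^{reg}$. Since $G$ is simply connected, its stabilizer in $W$ is the Weyl group of $H$, which fixes $z$. It follows that inertia fixes $z$, so $Y_z$ is a smooth scheme over $\Z_p^{nr}$.

Let $\sigma$ be the Frobenius. As $\cO$ is rational, some $n\in G(\overline\Q)$ conjugates $z$ to $\sigma z$ and centralizes $u$. It normalizes $H$, $P$ and $V$. Only its action on $Z_H$ matters, so we may take it from a fixed finite set. After enlarging $M$, it is integral and unramified at $p$. The map $[g,b]\mapsto[gn^{-1},nbn^{-1}]$ is an isomorphism $Y_z\to Y_{\sigma z}$. It restricts to the identity on the dense open subset $\cO$, and hence is a descent datum.

We obtain a smooth $\Z_p$-scheme $\mathcal Y$, proper over $G$. All points of $\cO(\Q_p)\cap G(\Z_p)$ lie in $\mathcal Y(\Z_p)$, and the non-degenerate ones are those reducing into the open orbit. By (7), $\mu_p$ is at most the canonical measure of $\mathcal Y(\Z_p)$, with equality on the open orbit. Geometrically, the complement of this orbit in the special fiber is the reduction of a fixed variety of dimension at most $2k-1$. By Deligne's bound it has $O(p^{2k-1})$ rational points. This proves (c). $\blacksquare$

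\vspace{2mm}

Proof of {\it Lemma \ref{classes}}: Put $s=\dim Z_H$ and $t=r-s$. We may assume $s\geqslant1$. After splitting into $O(X^\eps)$ subsets, we may also assume that
$$\omega_i(a(z))\leqslant\lambda\,\omega_i(a)\log q+O(1)$$
for a fixed dominant $a$ with $\rho(a)=d$. An invariant function $f$ of highest weight $\omega_i$ then satisfies $|f(z)|\ll q^{\lambda b}$, where $b=\omega_i(a)$. We call $b$ the {\it size} of $f$. We use generators $f_1,\dots,f_r\in\Z[T]^W$, one for each fundamental weight, normalized to vanish at $1$ when convenient. Their sizes $b_j$ add up to $d$, and their values determine $z$ up to $W$.

Let $\mathfrak m\subset\Q[T]^W$ be the ideal of the identity and put $\cV=\mathfrak m/\mathfrak m^2$. Through the exponential map, $\cV$ is graded by the degrees of $W$, whose sum is $\nu+r$. Let $\cV^e$ be the part of degree at least $e$.

(10) \quad Suppose that $f_1,\dots,f_{j-1}$ span $\cV/\cV^e$. Their values at a point $z$ satisfying (1) then leave $O(1)$ possibilities for $f_j(z)$ modulo $q^e$.

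Indeed, there are an integer $c\neq0$ and, for $l\geqslant j$, polynomials $F_l\in\Z[f_1,\dots,f_r]$ with two properties. They vanish to order $e$ at $1\in T$, and their linear part is $cf_l$ plus a combination of $f_1,\dots,f_{j-1}$. By (1), $F_l(z)\equiv0\bmod q^e$ and $f_i(z)\equiv0\bmod q$. Take two points with the same first $j-1$ coordinates, and let $x$ be the difference of their remaining coordinates. Subtracting gives $(c+qS)x\equiv0\bmod q^e$ for an integer matrix $S$. Hence $c^ex\equiv0\bmod q^e$, which proves (10).

Suppose that $s=1$. The fundamental character of smallest size has size at most $h+1$. It is non-constant on $Z_H$, and its value is prescribed modulo $q^2$. This gives the bound $q^{\lambda(h+1)-2}$. It implies the first assertion for $s=1$, since $\nu-\nu_H\geqslant h-1$ for every proper Levi subgroup.

In general, we shall order the generators and attach to them a permutation $e_1,\dots,e_r$ of the degrees, such that

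(11) \quad $f_j(z)$ is determined modulo $q^{e_j}$, up to $O(1)$ choices, by the preceding coordinates, and $\ell_j:=b_j-e_j\geqslant0$.

There are then $\ll q^{(\lambda-1)b_j+\ell_j}$ choices at step $j$, and $\sum\ell_j=\nu$. This settles the case $H=T$. For the other $H$, it suffices to omit steps for which the $\ell_j$ add up to at least $\nu_H$.

Let $G=SL_n$. Take the elementary symmetric functions $\sigma_i$ of the eigenvalues. Their sizes form a concave sequence vanishing at $i=0$ and $i=n$. We can therefore order them by increasing size so that the first $j$ are $\sigma_1,\dots,\sigma_\alpha,\sigma_{n-1},\dots,\sigma_{n-\beta}$, with $\alpha+\beta=j$. These generate the same algebra as the power sums of exponents $1,\dots,\alpha,-1,\dots,-\beta$. In a suitable graded basis of $\cV$, the power sum of exponent $m$ is $(m^2,\dots,m^n)$. By Vandermonde, (10) applies with $e_j=j+1$.

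By concavity, the size of $\sigma_i$ is at most $b_j\max(1,\min(i/\alpha,(n-i)/\beta))$. Summing over $i$ gives
$$2j(n^2-1)\leqslant b_j(n^2+j^2-2j).$$
This implies $b_j\geqslant j+1$, because $(j-1)(n^2-j^2)\geqslant0$. On $Z_H^{reg}$ there are $s+1$ distinct eigenvalues. The Jacobian of the determinant and the first $s$ power sums is again a nonzero Vandermonde determinant. So $f_1,\dots,f_s$ determine $z$ up to $O(1)$ choices, and we omit the last $t$ steps. Their sizes have mean at least $n+1$. Their $\ell_j$ therefore add up to at least $t(t+1)/2\geqslant\nu_H$.

Let $G$ be of type $B_n$, $C_n$ or $D_n$. Let $z_i^{\pm1}$ be the eigenvalues in the standard representation, put $y_i=z_i+z_i^{-1}-2$, and let $\sigma_j$ now denote the elementary symmetric functions of the $y_i$. The function $\sigma_j$ vanishes to order $2j$. Its size is $A_j=a_1+\dots+a_j$, which is concave and increasing in $j$ (for $j\leqslant n-1$ in type $D_n$). From $A_i\leqslant A_j\max(1,i/j)$ we get
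$$(12)\qquad A_j\geqslant\frac{2jd}{m+j(j-1)},\qquad m=n^2,\ n(n+1),\ n(n-1)\ \text{ in types }B_n,\ C_n,\ D_n.$$
In type $C_n$, take $\sigma_1,\dots,\sigma_n$, with degrees $2,4,\dots,2n$. In type $B_n$, take $S,\sigma_1,\dots,\sigma_{n-1}$ with the same degrees, where $S$ is the spin character, of size $A_n/2$. We have
$$S^2=\prod(y_i+4)=\sum_j4^{n-j}\sigma_j,$$
so (10) applies in both cases. The inequalities in (11) follow from (12) and, for $S$, from $d\leqslant(n-\frac12)A_n$. On $Z_H^{reg}$ the $y_i$ take $s$ distinct nonzero values, none equal to $-4$ when (1) holds. The first $s$ coordinates then have nonzero Jacobian, of Vandermonde or Cauchy--Vandermonde type. We omit the last $t$ steps. By concavity their sizes have mean at least $2n+1$, so their $\ell_j$ add up to at least $t^2\geqslant\nu_H$.

In type $D_n$, with $n\geqslant4$, let $S_\pm$ be the half-spin characters, of sizes $b_-\leqslant b_+$. Take $S_-,S_+,\sigma_1,\dots,\sigma_{n-2}$, with degrees $2,n,4,6,\dots,2n-2$. The identities
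$$(S_+-S_-)^2=\prod y_i,\qquad (S_++S_-)^2=\prod(y_i+4)$$
show that $S_+(z)\equiv S_-(z)\bmod q^n$ and that (10) applies at the other steps. By (12), $A_j\geqslant2j+2$ and $b_\pm\geqslant A_{n-2}/2\geqslant n$. This gives (11).

Up to isogeny, $H$ is a product of $s$ general linear groups and $SO_{2m}$, with $m=0$ or $m\geqslant2$. Assume $s\geqslant2$ and $t\geqslant1$. If $m=0$, then $S_\pm,\sigma_1,\dots,\sigma_{s-2}$ determine $z$ up to $O(1)$ choices. This follows from the same Jacobian argument, applied separately to the loci where one $y_i$ vanishes. The $t$ omitted sizes have mean at least $2n-1$, so their $\ell_j$ add up to at least $t^2\geqslant\nu_H$.

If $m\geqslant2$, then $S_+=S_-$, and $S_-,\sigma_1,\dots,\sigma_{s-1}$ suffice. The sum of their $\ell_j$ is at most
$$\frac x2+\frac{s-1}{n-2}(d-x)-s(s+1),\qquad x=A_{n-1}\in\Big[\frac d{n-1},\frac{2d}n\Big].$$
At both endpoints this is at most $s(2n-1-s)=\nu-t(t-1)\leqslant\nu-\nu_H$.

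Finally, let $G$ be exceptional. We take the degrees in increasing order, and the fundamental weights in the order shown below. The weights in braces are ordered afterwards. The lower bound for the size of $\omega_i$ is $d\min_j(\omega_i,\omega_j)/(\rho,\omega_j)$, rounded down.
\begin{center}\small
\begin{tabular}{llll}
&order&degrees&lower bounds for the sizes\\ \hline
$G_2$&$1,2$&$2,6$&$4.6,\ 8.4$\\
$F_4$&$4,1,\{3,2\}$&$2,6,8,12$&$6.5,\ 9.4,\ 13,\ 18.9$\\
$E_6$&$1,6,2,3,5,4$&$2,5,6,8,9,12$&$6.5,\ 6.5,\ 9.7,\ 13,\ 13,\ 19.5$\\
$E_7$&$7,1,2,6,\{3,5,4\}$&$2,6,8,10,12,14,18$&$7.8,\ 9.8,\ 14.7,\ 15.6,\ 19.7,\ 23.4,\ 29.5$\\
$E_8$&$8,1,7,2,\{6,3,5,4\}$&$2,8,12,14,18,20,24,30$&$10.7,\ 17.1,\ 21.5,\ 25.6,$\\
&&&$32.3,\ 34.2,\ 42.7,\ 51.3$
\end{tabular}
\end{center}
We check below that the leading minors of the generators outside braces, in a graded basis of $\cV$, are nonzero. Gaussian elimination then orders the remaining generators so that all leading minors are nonzero. Hence (11) holds.

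The image of $Z_H$ is a fixed variety of dimension $s$. On each irreducible subvariety, a coordinate is either constant or has fibers of smaller dimension. By induction, we may therefore omit some $t$ steps, at worst those with the smallest $\ell_j$. The table gives the following lower bounds for their sum, for $t=1,\dots,r-2$:
$$F_4:\ 1,\ 4.4;\qquad E_6:\ 1.5,\ 5.2,\ 9.2,\ 13.7;$$
$$E_7:\ 1.7,\ 5.5,\ 10.9,\ 16.5,\ 22.3;\qquad E_8:\ 2.3,\ 6.5,\ 15.2,\ 24.3,\ 33.8,\ 45.4.$$
These suffice, since $\nu_H$ is at most $1,4$ in type $F_4$ and at most $1,3,6,12,20,36$ in type $E$.

For $(E_8,E_6)$, the first coordinate is non-constant on $Z_H$, and only one further step is needed. Replacing the minimum by the maximum in the formula for the sizes gives $b_1\leqslant17.2$, then $b_j\leqslant29.2$ for $j\leqslant4$, and $b_j\leqslant55.2$ for all $j$. The count is thus $\ll q^{17.2\lambda-2}q^{55.2\lambda-18}\leqslant q^{73\lambda-20}$.

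To compute the minors, let $\delta_e$ be the coordinate of degree $e$ on $\cV$. It is a derivation at the identity, and it can be computed by restriction to a subgroup $Spin_{2n}$, with $n=4,5,6,8$ in types $F_4,E_6,E_7,E_8$. For even $e\leqslant2n-2$, normalize $\delta_e(\mathsf V)=1$, where $\mathsf V$ is the vector representation. Newton's identities and the expansion of $\log\cosh$ give, for any representation $\mathsf M$,
$$\delta_e(\textstyle\bigwedge^m\mathsf M)=\delta_e(\mathsf M)\displaystyle\sum_{j=1}^m(-1)^{j-1}j^{e-1}\binom{\dim\mathsf M}{m-j},\qquad \delta_e(S_\pm)=2^{n-2}(2^e-1)\frac{B_e}e,$$
with $B_e$ the Bernoulli numbers. The restrictions we need are
$$26=2+\mathsf V+S_++S_-,\qquad 52=\textstyle\bigwedge^2\mathsf V+\mathsf V+S_++S_-,$$
$$27=1+\mathsf V+S_+,\qquad 78=1+\textstyle\bigwedge^2\mathsf V+S_++S_-,$$
$$56=2\mathsf V+S_+,\quad 133=3+\textstyle\bigwedge^2\mathsf V+2S_-,\quad 912=2\mathsf V+2S_++2\bigwedge^3\mathsf V+\mathsf V\otimes S_-.$$
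After rescaling the columns, we obtain the matrices
$$\begin{pmatrix}1&1\\3&-7\end{pmatrix},\qquad
\begin{pmatrix}1&1&1\\4&-6&18\\25&-5&-101\end{pmatrix},\qquad
\begin{pmatrix}1&1&1&1\\3&-2&10&-2\\30&-10&-82&230\\54&24&-72&-456\end{pmatrix}.$$
Their rows are $(26,52)$, $(27,78,\bigwedge^227)$ and $(56,133,912,\bigwedge^256)$, and their columns are the degrees $2,6,8,10$ as far as needed. The pivots are $(1,-10)$, $(1,-10,-168)$ and $(1,-5,-168,-720)$. This settles $F_4$ and $E_7$. In type $E_6$, the differences between dual fundamental characters span the part of $\cV$ of odd degree. The Pfaffian term of $S_+$ shows that $\delta_5(27)\neq0$, which gives the remaining minors.

In type $E_8$ we use orbit sums as generators. Let $\Theta_m$ be the sum of the characters of $T$ of squared length $2m$. The first three generators are $\Theta_1,\Theta_2,\Theta_3$, and the fourth differs from $\Theta_4$ by a polynomial in these. For $e=8,12,14$, every decomposable invariant of degree $e$ is a multiple of the quadratic one. So $\delta_e$ is given by evaluating a harmonic polynomial on weights, and the $\delta_e(\Theta_m)$ are the coefficients of a cusp form of level one and weight $e+4$. This form is nonzero, since $248=\bigwedge^2\mathsf V+S_+$ gives $\delta_e(\Theta_1)=-180,\ -7560,\ 79200$. The three spaces of cusp forms have dimension one. As $\delta_2(\Theta_m)$ is proportional to $m\,\Theta_m(1)$, the rescaled matrix is
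$$\begin{pmatrix}1&1&1&1\\18&-24&216&-528\\84&252&-3348&-4284\\292&-1472&13888&147712\end{pmatrix}.$$
Its pivots are $1,-42,-2640,157248$, all nonzero. $\blacksquare$

\begin{thebibliography}{99}\small
\bibitem{AB} E. Assing, V. Blomer, {\it The density conjecture for principal congruence subgroups}, Duke Math. J. 173 (2024).
\bibitem{ABN} E. Assing, V. Blomer, P. Nelson, {\it Local analysis of the Kuznetsov formula and the density conjecture}, preprint (2024).
\bibitem{BV} D. Barbasch, D. Vogan, {\it Primitive ideals and orbital integrals in complex classical groups}, Math. Ann. 259 (1982); {\it Primitive ideals and orbital integrals in complex exceptional groups}, J. Algebra 80 (1983).
\bibitem{BR} M. Borovoi, Z. Rudnick, {\it Hardy--Littlewood varieties and semisimple groups}, Invent. Math. 119 (1995).
\bibitem{CM} D. Collingwood, W. McGovern, {\it Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.
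\bibitem{CHH} M. Cowling, U. Haagerup, R. Howe, {\it Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem{DH} H. Davenport, H. Heilbronn, {\it On the density of discriminants of cubic fields II}, Proc. Roy. Soc. London A 322 (1971).
\bibitem{FHMM} M. Fr\k{a}czyk, G. Harcos, P. Maga, D. Mili\'cevi\'c, {\it The density hypothesis for horizontal families of lattices}, Amer. J. Math. 146 (2024).
\bibitem{FLN} E. Frenkel, R. Langlands, B. C. Ng\^o, {\it Formule des traces et fonctorialit\'e: le d\'ebut d'un programme}, Ann. Sci. Math. Qu\'ebec 34 (2010).
\bibitem{GK} K. Golubev, A. Kamber, {\it On Sarnak's density conjecture and its applications}, Forum Math. Sigma 11 (2023).
\bibitem{GW} A. Gorodnik, B. Weiss, {\it Distribution of lattice orbits on homogeneous varieties}, Geom. Funct. Anal. 17 (2007).
\bibitem{HK} R. Hotta, M. Kashiwara, {\it The invariant holonomic system on a semisimple Lie algebra}, Invent. Math. 75 (1984).
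\bibitem{JK} S. Jana, A. Kamber, {\it On the local $L^2$-bound of the Eisenstein series}, Forum Math. Sigma 12 (2024).
\bibitem{M} F. Maucourant, {\it Homogeneous asymptotic limits of Haar measures of semisimple linear groups and their lattices}, Duke Math. J. 136 (2007).
\bibitem{R} R. Ranga Rao, {\it Orbital integrals in reductive groups}, Ann. of Math. 96 (1972).
\bibitem{Sa} J.-J. Sansuc, {\it Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981).
\bibitem{S} P. Sarnak, letter to S. D. Miller and N. Talebizadeh Sardari on optimal strong approximation (2015).
\bibitem{SX} P. Sarnak, X. Xue, {\it Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).
\end{thebibliography}

\end{document}
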